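\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[capitalize]{cleveref}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cay}{\mathcal{C}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Sweep-outs of convex cores]{Sweep-outs of convex cores and the rank of Kleinian groups}
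\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the work of Bers and Thurston, the convex core of a Kleinian group with $k$ generators has boundary of area at most $4\pi(k-1)$.
We prove that the entire convex core can be swept out by surfaces obeying the same bound.
It follows that a ball of radius $r$ embedded in the convex core satisfies $\cosh r\le 2k-1$, which proves a conjecture of McMullen.
It also follows that the rank of a congruence arithmetic Kleinian group is comparable to its covolume, that arithmetic Kleinian groups of bounded rank form finitely many commensurability classes, and that no lattice in $\PSL_2(\CC)$ has fixed price.
\end{abstract}

\maketitle

\section{Introduction}
The area inequality of Bers \cite{Be} says that if a non-elementary Kleinian group $G$ is generated by $k$ elements, then the quotient of its region of discontinuity has hyperbolic area at most $4\pi(k-1)$.
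Thurston \cite{Th} brought this bound from infinity into $\HH^3/G$: the boundary of the convex core is a hyperbolic surface of the same area, bent along a measured lamination.
Much is now known about this surface.
Its possible bending laminations were described by Bonahon-Otal \cite{BO} and, for surface groups with degenerate ends, by Baba-Ohshika \cite{BaO}.
Dular and Schlenker \cite{DS1,DS2} showed that a non-Fuchsian convex cocompact group is determined by the bending lamination, and also by the metric of the surface; see \cite{Du} for bending with cusps.

The interior of the convex core is less well understood.
For surface groups, it is filled by surfaces of bounded area (Thurston \cite{Th}, Canary \cite{Ca}), a fact which underlies the theory of geometric limits used in \cite{BaO}.
McMullen conjectured that the main consequence of this fact holds for every Kleinian group: the radius of a ball embedded in the convex core should be bounded in terms of the number of generators alone (see \cite{Bi,Bow,BS2}).
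Bowditch \cite{Bow} obtained a bound depending on the topological type of the manifold.
Biringer-Souto \cite{BS2} obtained a bound depending on the rank, i.e.\ the least number of generators, and on a lower bound for the injectivity radius.
For closed manifolds, White \cite{Wh} had bounded the length of the shortest closed geodesic in terms of the rank.

For closed manifolds, much more is known if the rank is replaced with the Heegaard genus, since a Heegaard splitting yields a sweep-out of bounded area.
In this way Bachman-Cooper-White \cite{BCW} bounded the radii of embedded balls, and Lackenby \cite{La} showed that the genus grows linearly in expanding families of coverings.
However, the rank can be smaller than the genus (Li \cite{Li}), and a generating set does not come with any surface.
Ab\'ert-Nikolov \cite{AN} showed that the growth of the rank in such coverings decides a case of the fixed price problem of Gaboriau \cite{Ga}: if the group had fixed price, then the growth would be sublinear.

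In this paper, we prove that the convex core of every Kleinian group with $k$ generators has a sweep-out of area at most $4\pi(k-1)$ (\cref{main}).
The group may be a lattice or geometrically infinite, and may have parabolic elements and torsion.
We deduce McMullen's conjecture, with a bound logarithmic in $k$ (\cref{ball}), and bounds for the Cheeger constant and the first eigenvalue of a lattice (\cref{cheeger}).
The latter imply that arithmetic Kleinian groups of bounded rank form finitely many commensurability classes (\cref{arithmetic}), which Biringer-Souto \cite{BS1} proved for closed manifolds with injectivity radius bounded below.
Finally, the rank does grow linearly in expanding families, so that no lattice in $\PSL_2(\CC)$ has fixed price (\cref{cost}).

For the proof, we map the Cayley graph of $G$ into $\HH^3$, take the convex hulls of larger and larger balls of the graph, and project them to the quotient.
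The argument then has two parts.
In \cref{enclosing}, we shall show that whenever such a projection lies in a domain $U$ with mean-convex boundary, it can be enclosed \emph{within $U$} by a surface of area at most $4\pi(k-1)+\epsilon$, however complicated the topology of $U$ is.
In \cref{growing}, we shall obtain $U$ by minimising area among the sets which a sweep-out has already reached, and shall thereby push the sweep-out a little further.

The first part adapts the shrinkwrapping in the proofs of the tameness theorem by Agol \cite{AgT} and Calegari-Gabai \cite{CG}.
We follow the $\CAT(-1)$ version due to Soma \cite{So}, from which we also borrow the covering construction in \cref{core}, and combine it with the tower of Papakyriakopoulos \cite{Pa}.
The second part uses surfaces of prescribed mean curvature in the manner of Gromov's $\mu$-bubbles \cite{Gr}, and a monotonicity argument of Bienstock-Seymour \cite{BSe}.
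The new ingredient is the continuity argument alternating between the two parts.

\section{Preliminaries}
\subsection{Kleinian groups and convex cores}
A \emph{Kleinian group} $G$ is a discrete subgroup of $\PSL_2(\CC)$, possibly with torsion, which we always assume to be non-elementary.
We write $H_G\subset\HH^3$ for the convex hull of its limit set.
The \emph{convex core} of $M=\HH^3/G$ is $C(M)=H_G/G$.
If $G$ is a lattice, then $C(M)=M$.

Regard $\PSL_2(\CC)$ as a real algebraic group.
Then either $G$ is Zariski dense, or it preserves a plane and its Zariski closure contains the corresponding conjugate of $\PSL_2(\RR)$.
In the latter case $C(M)$ has volume $0$.
In the former case we shall use the following basepoint.

\begin{lemma}
\label{basepoint}
Let $G$ be a Zariski dense Kleinian group generated by $k$ elements.
Then there are generators $s_1,\dots,s_k$ and a point $x\in\HH^3$ lying in the interior of the convex hull of the points $s_i^{\pm1}x$.
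Such a point lies in $\Int H_G$.
\end{lemma}
\begin{proof}
Call an element primitive if it belongs to a generating $k$-tuple.
We first show that some primitive element has $\tr^2\notin\RR$.
Suppose not.
After lifting generators $s_i$ to $\SL_2(\CC)$, every trace is an integral polynomial in the traces of the products $s_{i_1}\cdots s_{i_l}$ with $i_1<\dots<i_l$ (see \cite{Ho}), and these products are primitive.

If $k=2$, let $\alpha,\beta,\gamma$ be the traces of $s_1,s_2,s_1s_2$.
Their squares are real, and so is that of $\tr(s_1s_2^{-1})=\alpha\beta-\gamma$; hence $\alpha\beta\gamma$ is real.
Every squared trace is independent of the signs of the lifts, and so is an integral polynomial in $\alpha^2,\beta^2,\gamma^2,\alpha\beta\gamma$.
It is therefore real, contradicting Zariski density.

Suppose that $k\ge3$.
Some primitive element has non-real trace, so we can assume that $s_1$ is loxodromic and that $s_2$ does not preserve its axis.
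Then $G_1=\langle s_1,\dots,s_{k-1}\rangle$ is non-elementary.
We have $\tr^2(ws_k)\in\RR$ for all $w\in G_1$, hence for all $w$ in its Zariski closure.
Thus $G_1$ is not Zariski dense; after conjugation it preserves $\RR\cup\{\infty\}$, and $\tr(ws_k)\in\RR\cup i\RR$ for all $w\in\SL_2(\RR)$.
By analyticity, the real or the imaginary part of this function of $w$ vanishes identically.
So $s_k$ or $is_k$ is a real matrix, and $G$ preserves a plane, which is again a contradiction.

We can therefore assume that $s_1=\mathrm{diag}(\lambda,\lambda^{-1})$ with $\lambda^2\notin\RR$ and $|\lambda|\neq1$, and that $s_2=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ does not preserve the axis $\ell$ of $s_1$.
By discreteness, $abcd\ne0$.
Replacing $s_2$ with $s_1s_2$ if necessary, we have $a/d\notin\RR$, that is, $s_2(\infty)$ and $s_2^{-1}(\infty)$ are linearly independent over $\RR$.
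For $z\in\ell$, let $v_\pm$ be the components orthogonal to $\ell$ of the unit vectors at $z$ pointing to $s_2^{\pm1}z$.
Fix $z$ so close to $\infty$ that $v_+$ and $v_-$ are independent, and let $x$ approach $z$ along the ray issuing from $z$ in the direction $v_++v_-$.

If the conclusion fails for $x$, there is a unit vector $\xi$ at $x$ having non-positive inner products with the directions to $s_1^{\pm1}x$ and $s_2^{\pm1}x$.
The first two of these directions point strictly into the tube around $\ell$ through $x$, and are exchanged by the half-turn around the line $xz$.
Hence their sum is a non-zero vector pointing to $z$.
A limit of such vectors $\xi$ as $x\to z$ is thus orthogonal to $\ell$, and has non-positive inner products with $v_+$, $v_-$ and $-(v_++v_-)$.
No unit vector has these properties, so the conclusion holds for $x$ close to $z$.

Finally, if $x\notin\Int H_G$, then $x$ lies on the boundary of the closed $d(x,H_G)$-neighbourhood of $H_G$.
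This is impossible, since that neighbourhood is convex and contains $Gx$.
\end{proof}

\subsection{Sets of finite perimeter}
Let $N$ be an oriented Riemannian $3$-manifold without boundary.
The \emph{total variation} $|Du|$ of a locally integrable function $u$ is the supremum of $\int u\dv\xi$ over compactly supported smooth vector fields with $|\xi|\le1$.
The \emph{perimeter} $\Per(E)$ of a measurable set is the total variation of its characteristic function $\chi_E$.
For a domain with Lipschitz boundary, it is the area of the boundary.
Measurable sets are considered up to null sets.
On an orbifold which is the quotient of a manifold by a finite group, perimeter and volume are those of the preimage divided by the order of the group.
We use the following standard facts, for which we refer to \cite{Fe,Ma}.

\begin{enumerate}[(P1)]
\item A sequence of sets of bounded perimeter has a subsequence converging in $L^1_{\mathrm{loc}}$, and the perimeter is lower semi-continuous under such convergence.
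\item $\Per(E\cup F)+\Per(E\cap F)\le\Per(E)+\Per(F)$.
\item $|Du|=\int_\RR\Per(\{u>s\})\,ds$.
\item The multiplicity function of a finite real Lipschitz $3$-chain has compact support, and its total variation is at most the mass of the boundary of the chain.
\item If $p$ is a local isometry and $F$ is relatively compact in its domain, or if $p$ is a finite orbifold covering, then $\Per(p(F))\le\Per(F)$.
Indeed, the function counting preimages in $F$ has total variation at most $\Per(F)$, and (P3) applies.
\item If $N$ is a complete hyperbolic manifold and $F\setminus C(N)$ is relatively compact, then $\Per(F\cap C(N))\le\Per(F)$, because the nearest point retraction is $1$-Lipschitz.
\item Let $h$ be a smooth function with compact support.
Suppose that $U$ minimises $\Per(F)+\int_{N\setminus F}h$ with respect to modifications in a small ball around each point.
Then $U$ is represented by an open set with smooth properly embedded boundary, whose mean curvature is $h$ (see also \cite[\S2]{ZZ}).
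\end{enumerate}
Our sign convention is that balls have positive mean curvature.
An open set with smooth, possibly empty boundary is \emph{mean-convex} if its mean curvature is non-negative.

\begin{lemma}
\label{symmetrise}
Let $\Delta$ be a finite group of isometries of $N$, let $h\ge0$ be an integrable $\Delta$-invariant function, possibly zero, and set $J(F)=\Per(F)+\int_{N\setminus F}h$.
For every $F$ there is a $\Delta$-invariant set $F'$ with $J(F')\le J(F)$ and $\bigcap_{g\in\Delta}gF\subset F'\subset\bigcup_{g\in\Delta}gF$.
\end{lemma}
\begin{proof}
Let $u$ be the average of the functions $\chi_{gF}$.
By (P3), $\int_0^1J(\{u>s\})\,ds\le J(F)$, so we can take $F'=\{u>s\}$ for some $s\in(0,1)$.
\end{proof}

\subsection{Upper curvature bounds}
We need the following results on $\CAT(\kappa)$ spaces.
\begin{enumerate}[(C1)]
\item The universal cover of a complete connected length space which is locally $\CAT(-1)$ is $\CAT(-1)$, and hence contractible \cite[II.4.1]{BH}.
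\item For a geodesic triangle in a $\CAT(-1)$ space, the natural map from its comparison triangle in $\HH^2$ extends to a $1$-Lipschitz map of the solid triangle (Reshetnyak \cite{Re}).
\item A hyperbolic $3$-manifold with smooth boundary is locally $\CAT(-1)$ for its path metric if there is no boundary point at which both principal curvatures are negative (Alexander-Berg-Bishop \cite{ABB}).
\item The hyperbolic cone over a $\CAT(1)$ space is $\CAT(-1)$.
A finite piecewise spherical complex which is locally $\CAT(1)$ is $\CAT(1)$ unless it contains an isometrically embedded circle of length less than $2\pi$ \cite[II.3.14, II.5.4]{BH}.
\end{enumerate}

\section{Main theorems}
\label{statements}
A \emph{sweep-out} of $C(M)$ is an increasing family $\{E_t\}_{t\in[0,1]}$ of measurable sets with $E_0=\emptyset$ and $E_1=C(M)$ such that $\vol(E_t\cap K)$ is continuous in $t$ for every compact set $K$.
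Perimeters are measured in $M$, so they include the part of the boundary lying on $\partial C(M)$.

\begin{theorem}
\label{main}
Let $G$ be a Kleinian group generated by $k$ elements, and set $M=\HH^3/G$.
Then $C(M)$ has a sweep-out $\{E_t\}$ such that
$$\Per(E_t)\le4\pi(k-1)\quad\text{for every } t\in[0,1].$$
\end{theorem}

\begin{remark}
The constant is optimal for every $k\ge2$, since equality holds at $t=1$ for a Zariski dense Schottky group.
The theorem controls areas only, and we do not claim a bound for the Heegaard genus.
\end{remark}

The first consequence is McMullen's conjecture.

\begin{corollary}
\label{ball}
If $G$ is generated by $k$ elements and $C(\HH^3/G)$ contains an embedded hyperbolic ball of radius $r$, then $\cosh r\le2k-1$.
\end{corollary}

For $M$ of finite volume, let $h(M)$ be the infimum of $\Per(E)/\vol(E)$ over the sets with $0<\vol(E)\le\vol(M)/2$.
Let $\lambda_1(M)$ be the bottom of the spectrum of the Laplacian on functions of mean zero.

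\begin{corollary}
\label{cheeger}
Let $G_0$ be a lattice having a subgroup of finite index generated by $k$ elements, and set $M_0=\HH^3/G_0$.
Then
$$h(M_0)\vol(M_0)\le8\pi(k-1),\qquad\min\{\lambda_1(M_0),1\}\vol(M_0)\le54(k-1).$$
\end{corollary}

\begin{corollary}
\label{arithmetic}
Every congruence arithmetic Kleinian group $G$ satisfies
$$\rank(G)\ge1+\vol(\HH^3/G)/72.$$
For each $k$, the arithmetic Kleinian groups generated by $k$ elements, congruence or not, form finitely many commensurability classes up to conjugation.
\end{corollary}

In the other direction, the rank of a lattice is at most a constant multiple of its covolume, by Gelander \cite{Ge}.

\begin{corollary}
\label{cost}
Let $G$ be a lattice in $\PSL_2(\CC)$.
\begin{enumerate}[{\rm (1)}]
\item If $G_i$ are subgroups of finite index whose Schreier graphs, for a fixed finite generating set, are expanders, then there is $c>0$ with $\rank(G_i)-1\ge c\,[G:G_i]$ for all $i$.
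\item The group $G$ has an essentially free probability measure preserving action of cost $1$, and another of cost greater than $1$.
\end{enumerate}
\end{corollary}

We shall derive \cref{main} from a discrete version of it, for which we fix some notation.
We can assume that $G$ is Zariski dense, for otherwise $C(M)$ is a null set.
By Selberg's lemma, $G$ has a torsion-free normal subgroup $\Gamma$ of finite index $n$.
We set
$$N=\HH^3/\Gamma,\qquad C=C(N),\qquad\Delta=G/\Gamma,\qquad A=4\pi n(k-1).$$
If $G$ is torsion-free, one can take $\Gamma=G$ and ignore $\Delta$.
Let $\nu$ be a $\Delta$-invariant probability measure on $C$ with positive continuous density.
For $\delta,\epsilon>0$, a \emph{$(\delta,\epsilon)$-chain} is a finite sequence $\emptyset=E_0,E_1,\dots,E_m$ of $\Delta$-invariant subsets of $C$, not necessarily increasing, such that
$$\Per(E_i)\le A+3\epsilon,\qquad\nu(E_i\setminus E_{i-1})\le\delta\qquad(1\le i\le m).$$

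\begin{theorem}
\label{chain}
For all $\delta,\epsilon>0$, there is a $(\delta,\epsilon)$-chain ending at $C$.
\end{theorem}

\section{Two-convex manifolds}
In this section, we describe the manifolds in which surfaces will be straightened.
For the relation between two-convexity and curvature bounds in Euclidean space, see \cite{AKP}.
A \emph{wedge at} $p\in\HH^3$ is the intersection of two closed half-spaces, possibly equal, whose boundary planes contain $p$.

\begin{definition}
\label{two-convex}
A connected oriented hyperbolic $3$-manifold $Y$ with possibly empty boundary is \emph{two-convex} if its path metric is complete, and each boundary point has a neighbourhood modelled isometrically on a neighbourhood of a boundary point $p$ of one of the following subsets of $\HH^3$:
\begin{enumerate}[(a)]
\item the closure of a domain whose boundary near $p$ is smooth with non-negative mean curvature;
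\item the closure of the complement of finitely many wedges at $p$ which have a common interior point.
\end{enumerate}
\end{definition}

In the case (b), use the projective model centred at $p$, and let $e$ be a common interior point.
The wedges are convex cones containing $e$ in their interiors, so their union is the region on one side of a Lipschitz graph in the direction $e$.
Thus the boundary is locally a Lipschitz graph in both cases.
Every connected covering of a two-convex manifold is two-convex.

\begin{lemma}
\label{cat}
A two-convex manifold is locally $\CAT(-1)$.
\end{lemma}
\begin{proof}
In the case (a), this follows from (C3).
In the case (b), the model is the hyperbolic cone over a closed polygonal disc $L$ in the unit sphere at $p$.
With its path metric, $L$ is locally $\CAT(1)$, since its links are arcs or circles of length $2\pi$.
By (C4), it suffices to exclude a simple closed polygon $c\subset L$ of length less than $2\pi$ which is locally shortest in $L$.

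Such a curve lies in an open hemisphere, and hence in a closed round disc $B$ of radius less than $\pi/2$.
The directions of a wedge form a lune, which contains a pair of antipodal points and is the closure of its interior.
Therefore the complement of $B$ is not contained in $L$.
Since this complement is connected and disjoint from $c$, the disc bounded by $c$ in $L$ lies in $B$.
Being a polygon in an open hemisphere, this disc has a corner of angle less than $\pi$, at an extreme point of its convex hull.
We can shorten $c$ within $L$ at that corner, which is a contradiction.
\end{proof}

\begin{lemma}
\label{straighten}
Let $D$ be two-convex, and let $\Sigma\subset\Int D$ be a closed connected oriented surface of genus $g$.
For every $\epsilon>0$, the surface $\Sigma$ is homologous in $\Int D$ to a real Lipschitz cycle of mass at most $4\pi\max\{g-1,0\}+\epsilon$.
\end{lemma}
\begin{proof}
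By \cref{cat} and (C1), $D$ is aspherical, which settles the case $g=0$.
Otherwise take a connected $d$-fold covering $\Sigma_d$ of $\Sigma$, and a one-vertex triangulation of it, which has $4d(g-1)+2$ triangles.
Homotope the map $\Sigma_d\to D$ so that the edges become local geodesics.
The boundary of each triangle lifts to a geodesic triangle in the universal cover, which we fill using (C2).
By asphericity, the resulting Lipschitz map is homotopic to the original one.
Its area is at most $\pi(4d(g-1)+2)$.

Cover the part of the image lying on $\partial D$ by finitely many charts in which $D$ is the region above a Lipschitz graph.
In each chart in turn, push points upwards by a small multiple of a smooth non-negative cut-off function.
This homotopes the map into $\Int D$, and multiplies its area by a factor arbitrarily close to $1$.
Since $\Int D\to D$ is a homotopy equivalence, it remains only to divide the cycle by $d$ and to take $d$ large.
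\end{proof}

\section{Enclosing polyhedra}
\label{enclosing}
We now consider a family of convex polyhedra tied to a graph in such a way that all their vertices are hidden.
We shall enclose them by a surface whose area depends only on the graph.
Let $\varpi\colon\HH^3\to N$ be the projection.

\begin{definition}
\label{scaffold}
A \emph{scaffold} in a hyperbolic $3$-manifold $Y$ consists of a finite connected graph $X$ with a continuous map $f\colon X\to\Int Y$, and finitely many compact convex $3$-dimensional polyhedra $P_a\subset\HH^3$ with isometric immersions $f_a\colon P_a\to\Int Y$.
We require that there be a number $\rho>0$, non-empty connected spaces $T_a$, and continuous maps $j_a\colon T_a\to P_a$ and $q_a\colon T_a\to X$ such that
\begin{enumerate}[(a)]
\item $f_a\circ j_a=f\circ q_a$;
\item every vertex of $P_a$ is at distance less than $\rho$ from $j_a(T_a)$;
\item every point of $X$ has the form $q_a(z)$, for some $a$ and $z$ such that $P_a$ contains the $\rho$-ball around $j_a(z)$.
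\end{enumerate}
The \emph{body} of the scaffold is the compact connected set $O=\bigcup_af_a(P_a)$.
\end{definition}

A scaffold lifts to every covering of $Y$ to which $f$ lifts.
Indeed, we can lift $f_a$ so that (a) holds at one point of $T_a$, and then it holds on the whole of $T_a$ by connectedness.

\begin{proposition}
\label{enclose}
Let $U\subset N$ be a mean-convex open set containing the body $O$ of a scaffold with $f_a=\varpi|P_a$ and $b_1(X)\ge1$.
Then for every $\epsilon>0$ there is a set $F$ with $O\subset F\subset U$ and
$$\Per(F)\le4\pi(b_1(X)-1)+\epsilon.$$
\end{proposition}

The proof occupies the rest of this section.

\subsection{General position}
Dilate each $P_a$ in the projective model, from one of its interior points, by a common factor $\lambda>1$.
If $\lambda$ is close to $1$, we obtain a scaffold in $U$ with a larger body.
If finitely many $\Gamma$-translates of the dilated polyhedra have a common point for one value of $\lambda$, then they have a common interior point for every larger value.
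There are only countably many such finite collections.
Hence, choosing $\lambda$ outside a countable set, we can assume the following.
\begin{itemize}
\item[$(*)$] Any finitely many polyhedra $\gamma P_a$, with $\gamma\in\Gamma$, which have a common point have a common interior point.
\end{itemize}

By a \emph{stage}, we mean a two-convex manifold $Y$ with an isometric immersion $p\colon Y\to N$ sending $\Int Y$ into $U$, together with a lift of our scaffold to a scaffold in $Y$.
We keep the symbols $f$, $f_a$ and $O$ for the lifted maps and their body, so that $p\circ f_a=\varpi|P_a$.
The closure of the component of $U$ containing the body is a stage.

\begin{claim}
\label{body}
In every stage, $O$ is a compact polyhedral $3$-manifold in $\Int Y$, and each component of $Y\setminus\Int O$ is two-convex.
\end{claim}
\begin{proof}
Let $v$ be a vertex of $P_a$.
Take $z\in T_a$ with $d(v,j_a(z))<\rho$, and $z'\in T_b$ as in (c) with $q_b(z')=q_a(z)$.
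The image under $f_a$ of the segment from $j_a(z)$ to $v$ is a geodesic of length less than $\rho$ starting at $f_b(j_b(z'))$.
Hence $f_a(v)\in f_b(\Int P_b)$.

Now let $y\in O$ lie in none of the open sets $f_b(\Int P_b)$.
It has finitely many preimages in the polyhedra, and none of them is a vertex.
So $O$ coincides near $y$ with a finite union of wedges at $y$.
By $(*)$, these wedges have a common interior point.
Thus $\partial O$ is a Lipschitz graph near $y$, and $Y\setminus\Int O$ has the form in \cref{two-convex}-(b) there.
Completeness is inherited from $Y$.
\end{proof}

\subsection{The tower}
We first discard the part of $\pi_1(Y)$ which is not carried by the body.

\begin{claim}
\label{core}
For every stage $Y$, there are a stage $Z$ and a compact connected submanifold $V\subset\Int Z$ with the following properties.
\begin{enumerate}[{\rm (i)}]
\item There is an isometric immersion $Z\to Y$, compatible with the scaffolds, which maps the body of $Z$ homeomorphically onto that of $Y$.
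\item The body $O$ lies in $\Int V$, the map $\pi_1(O)\to\pi_1(V)$ is surjective, and $\pi_1(V)\to\pi_1(Z)$ is an isomorphism.
\end{enumerate}
\end{claim}
\begin{proof}
Start with the union $V$ of $O$ and an outer collar of $\partial O$.
As long as $\partial V$ has a compressing disc in $\Int Y\setminus\Int V$, add a $2$-handle to $V$ along that disc.
This process terminates, and $\pi_1(O)\to\pi_1(V)$ remains surjective.

Each component $W$ of $V\setminus\Int O$ contains exactly one component $\partial_WO$ of $\partial O$.
Dually, $W$ is obtained from $(W\cap\partial V)\times[0,1]$ by attaching $1$-handles, so the components of $W\cap\partial V$ are $\pi_1$-injective in $W$.
By the loop theorem, they are also $\pi_1$-injective in $Y\setminus\Int V$.
It follows that $W$ is $\pi_1$-injective in the component of $Y\setminus\Int O$ containing it.

Let $Z_W$ be the covering of that component associated with $\pi_1(W)$.
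It contains a homeomorphic lift of $W$ whose inclusion is an isomorphism on $\pi_1$, and the copy of $\partial_WO$ in this lift is a boundary component of $Z_W$.
Let $Z$ be obtained by gluing every $Z_W$ to $O$ along $\partial_WO$.
Then $Z$ immerses isometrically into $Y$ and contains a copy of $V$, and $\pi_1(V)\to\pi_1(Z)$ is an isomorphism by van Kampen's theorem.
The manifolds $Z_W$ are two-convex by \cref{body}, the set $O$ is compact, and every boundary point of $Z$ is a boundary point of some $Z_W$.
Therefore $Z$ is two-convex.
\end{proof}

\begin{claim}
\label{top}
There is a stage $Z$ with a submanifold $V$ as in \cref{core}-{\rm(ii)} such that $\pi_1(X)\to\pi_1(V)$ is surjective.
\end{claim}
\begin{proof}
There are only finitely many triples $(a,b,\gamma)$ with $\gamma\in\Gamma$ and $P_a\cap\gamma P_b\ne\emptyset$.
In any stage, the maps $f_a$ and $f_b\circ\gamma^{-1}$ are two lifts of $\varpi$ on the connected set $P_a\cap\gamma P_b$.
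Hence they agree either everywhere or nowhere on it.
Define the \emph{complexity} of the stage to be the number of triples for which they agree.
Any two points of the polyhedra having the same image in the stage are related by one of these triples.

Take a stage of least complexity, and apply \cref{core} to get $Z$ and $V$.
By (i), the complexity is unchanged.
Suppose that $f_*\pi_1(X)$ is a proper subgroup of $\pi_1(Z)$, and let $Y'$ be the associated covering of $Z$.
The scaffold lifts, so $Y'$ is a stage, and its body $O'$ maps onto $O$.
If this map were injective, its inverse would lift $O$ to $Y'$.
This is impossible because $\pi_1(O)\to\pi_1(Z)$ is surjective.
So some pair of points is identified in $Z$ but not in $Y'$, whereas all points identified in $Y'$ are identified in $Z$.
Thus $Y'$ has smaller complexity, which is a contradiction.
\end{proof}

\subsection{The area bound}
Take $Z$ and $V$ as in \cref{top}, and let $g_1,\dots,g_l$ be the genera of the components of $\partial V$.
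By Poincar\'e duality, the image of $H_1(\partial V;\RR)$ in $H_1(V;\RR)$ has dimension $\sum g_i$.
Therefore $\sum g_i\le b_1(V)\le b_1(X)$, and
$$\sum_i\max\{g_i-1,0\}\le b_1(X)-1.$$
By \cref{body}, we can apply \cref{straighten} in the components of $Z\setminus\Int O$.
We obtain a real Lipschitz $3$-chain $c$ in $\Int Z\setminus O$ such that $\partial V+\partial c$ has mass at most $4\pi(b_1(X)-1)+\epsilon$.

Let $u$ be the multiplicity function of $V+c$.
It has compact support in $\Int Z$, and equals $1$ on $O$.
By (P3) and (P4), there is $s\in(0,1)$ with $\Per(\{u>s\})\le4\pi(b_1(X)-1)+\epsilon$.
The set $F=p(\{u>s\})$ lies in $U$ and contains the original body, and by (P5) its perimeter obeys the same bound.
This proves \cref{enclose}. \qed

\section{Growing the convex hull}
\label{growing}
In this section, we prove \cref{chain} and deduce \cref{main}.
Fix $\delta,\epsilon>0$, and let $\cR$ be the family of all sets occurring in $(\delta,\epsilon)$-chains.
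It has the following properties.
\begin{enumerate}[(R1)]
\item If $E\in\cR$, and $F\subset C$ is $\Delta$-invariant with $\Per(F)\le A+3\epsilon$ and $\nu(F\setminus E)\le\delta$, then $F\in\cR$.
\item The family $\cR$ is compact in $L^1(\nu)$.
\end{enumerate}
The first holds by definition, and the second follows from the first and (P1).

\subsection{Mean-convex barriers}
\begin{lemma}
\label{barrier}
Let $O\subset\Int C$ be a $\Delta$-invariant finite union of projections of compact convex $3$-dimensional polyhedra.
Suppose that $O$ is contained, up to a null set, in some $E\in\cR$ with $\Per(E)\le A+\epsilon$.
Then there is a mean-convex open set $U\in\cR$ containing every point of $O$.
\end{lemma}
\begin{proof}
We first enlarge $E$ so that it contains a neighbourhood of $O$.
Write $O$ as a finite union of small embedded convex $3$-dimensional polyhedra.
Let $Q$ be one of them, and $Q_\sigma$ its $\sigma$-neighbourhood.
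By (P2),
$$\Per(E\cup Q_\sigma)\le\Per(E)+\Per(Q_\sigma)-\Per(E\cap Q_\sigma).$$
As $\sigma\to0$, we have $\Per(Q_\sigma)\to\Per(Q)$, and $E\cap Q_\sigma\to Q$ in $L^1$.
So (P1) gives $\limsup\Per(E\cup Q_\sigma)\le\Per(E)$.
We treat the polyhedra in turn with small values of $\sigma$, and then apply \cref{symmetrise}.
By (R1), this yields $F_0\in\cR$ containing a neighbourhood of $O$ with $\Per(F_0)\le A+2\epsilon$.

Choose a $\Delta$-invariant compact smooth domain $B\subset F_0\cap\Int C$ with $O\subset\Int B$.
Let $\xi$ be a compactly supported smooth vector field with $|\xi|\le1$ extending the outward unit normal of $\partial B$.
Choose a smooth $\Delta$-invariant function $h\ge0$, with compact support in $\Int C$, such that $h\ge\dv\xi$ on $B$ and $\int_{N\setminus B}h\le\epsilon$.
Set
$$J(F)=\Per(F)+\int_{N\setminus F}h.$$
Since $\Per(B)=\int_B\dv\xi$ and $\Per(F\cap B)\ge\int_{F\cap B}\dv\xi$, we see from (P2) that
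\begin{equation}
\label{add B}
J(F\cup B)-J(F)\le\int_{B\setminus F}(\dv\xi-h)\le0
\end{equation}
for every set $F$ of finite perimeter.

By (R2) and (P1), there is a set $U$ minimising $J$ among the members of $\cR$ containing $B$.
It satisfies $J(U)\le J(F_0)\le A+3\epsilon$.
We show that $U$ is a local minimiser without any constraint.
Let $\beta\subset N$ be a ball so small that $\nu(\Delta\beta\cap C)\le\delta$, and suppose that a set $F$ agrees with $U$ outside $\beta$ and has $J(F)<J(U)$.
By \eqref{add B} and (P6), replacing $F$ with $(F\cup B)\cap C$ does not increase $J$.
\cref{symmetrise} then gives a $\Delta$-invariant set $F'$ with
$$B\subset F'\subset C,\qquad F'\setminus U\subset\Delta\beta,\qquad\Per(F')\le J(F')<J(U)\le A+3\epsilon.$$
By (R1), we have $F'\in\cR$, contradicting the choice of $U$.

By (P7), $U$ is an open set whose boundary is smooth with mean curvature $h\ge0$.
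It contains almost all of $B$, and hence all of $\Int B$.
\end{proof}

\subsection{The continuity argument}
Take $s_1,\dots,s_k$ and $x$ as in \cref{basepoint}.
Let $\cay$ be the Cayley graph of $G$, with an edge of length $1$ from $g$ to $gs_i$ for each $g\in G$ and each $i$.
Let $j\colon\cay\to\HH^3$ be the equivariant map sending $g$ to $gx$ and each edge to a geodesic segment at constant speed.
The graph $X=\cay/\Gamma$ has $n$ vertices and $nk$ edges, so that
$$4\pi(b_1(X)-1)=A.$$
Let $f\colon X\to N$ be the map induced by $j$.

Fix a small $r>0$.
Let $T_i\subset\cay$ be the closed $r$-neighbourhood of the edge from $1$ to $s_i$.
For $t\ge r$, let $T(t)\subset\cay$ be the closed $t$-ball around $1$.
Let $P_i$ and $P(t)$ be the convex hulls of $j(T_i)$ and $j(T(t))$ respectively.
These are compact convex polyhedra in $\Int H_G$, whose vertices lie in $j(T_i)$ and $j(T(t))$ respectively.
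By the choice of $x$, we have $x\in\Int P(r)$.
Since $P_i$ contains both $P(r)$ and $s_iP(r)$, the entire segment $[x,s_ix]$ lies in $\Int P_i$.

Consider the polyhedra $gP_i$ and $gP(t)$, where $g$ runs over representatives of $G/\Gamma$.
Together with $f$, they form a scaffold in $N$.
Indeed, take $gT_i$ and $gT(t)$ as the connected spaces in \cref{scaffold}, and the restrictions of $j$ and of $\cay\to X$ as the maps.
Then (a) and (b) hold for any $\rho>0$, and (c) holds for small $\rho$ because $[x,s_ix]\subset\Int P_i$.
Let $O_t\subset\Int C$ be the body of this scaffold, which is $\Delta$-invariant.

\begin{proof}[Proof of \cref{chain}]
Let $I$ be the set of $t\ge r$ for which some $E\in\cR$ with $\Per(E)\le A+\epsilon$ contains $O_t$.
The sets $O_t$ increase with $t$.

As $r\to0$, the convex sets $P_i$ shrink to segments, so their volumes and boundary areas tend to $0$.
Moreover $P(r)\subset P_1$.
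By (P2) and (P5), we can choose $r$ so that $\nu(O_r)\le\delta$ and $\Per(O_r)\le A$.
Then $O_r\in\cR$, and $r\in I$.

Suppose that $t\in I$.
By \cref{barrier}, there is a mean-convex open set $U\in\cR$ containing $O_t$.
Since $P(t)$ varies continuously in the Hausdorff topology, $U$ contains $O_{t'}$ for some $t'>t$.
By \cref{enclose} and \cref{symmetrise}, there is a $\Delta$-invariant set $F$ with
$$O_{t'}\subset F\subset U,\qquad\Per(F)\le A+\epsilon.$$
As $F\subset U$, the property (R1) shows that $F\in\cR$.
Hence $t'\in I$.

Now let $t_i\in I$ increase to $\tau=\sup I$, with corresponding sets $E_i\in\cR$.
By (R2) and (P1), a subsequence converges to a set $E\in\cR$ with $\Per(E)\le A+\epsilon$ which contains every $O_{t_i}$.
If $\tau$ were finite, then $\bigcup_iP(t_i)$ would contain $\Int P(\tau)$, and so $\tau\in I$, contradicting the preceding paragraph.
Thus $\tau=\infty$, and $\bigcup_iP(t_i)$ is the convex hull of $Gx$, which contains $\Int H_G$.
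Therefore $C=E\in\cR$.
\end{proof}

\subsection{From chains to a sweep-out}
The argument for the next lemma is that of Bienstock-Seymour \cite{BSe} for graphs.

\begin{lemma}
\label{monotone}
There is an increasing $(\delta,\epsilon)$-chain ending at $C$.
\end{lemma}
\begin{proof}
Fix $m$ such that there is a chain $E_0,\dots,E_m=C$.
By (P1), among all such chains we can choose one minimising $\sum\Per(E_i)$ and, subject to this, minimising $\sum\nu(E_i)$.

Let $1<i<m$.
If $\Per(E_{i-1}\cup E_i)<\Per(E_i)$, then replacing $E_i$ with $E_{i-1}\cup E_i$ gives a chain of smaller total perimeter.
So this does not happen, and (P2) gives $\Per(E_{i-1}\cap E_i)\le\Per(E_{i-1})$.
Replacing $E_{i-1}$ with $E_{i-1}\cap E_i$ therefore gives a chain whose total perimeter is no larger.
By our choice, $\nu(E_{i-1}\cap E_i)=\nu(E_{i-1})$, that is, $E_{i-1}\subset E_i$.
For $i=1$ and $i=m$, this inclusion is trivial.
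\end{proof}

\begin{proof}[Proof of \cref{main}]
For each positive integer $l$, take an increasing $(1/l,1/l)$-chain ending at $C$.
For rational $t\in[0,1]$, let $E_t^l$ be its first member of $\nu$-measure at least $t$, so that $t\le\nu(E_t^l)\le t+1/l$.
By (P1) and a diagonal argument, we can assume that $E_t^l$ converges to a set $E_t$ for every rational $t$.
These sets are $\Delta$-invariant and increase with $t$, and they satisfy $\nu(E_t)=t$ and $\Per(E_t)\le A$.
For irrational $t$, let $E_t$ be the union of the $E_s$ with rational $s<t$.
By (P1), the same properties hold for all $t$.
The sets $E_t/\Delta$ form a sweep-out of $C(M)$ with perimeters at most $A/n=4\pi(k-1)$.
\end{proof}

\section{Proofs of the corollaries}
\begin{proof}[Proof of \cref{ball}]
Some member of the sweep-out contains exactly half the volume of the ball.
Among the surfaces bisecting the volume of a hyperbolic ball, an equatorial disc has the least area \cite{BCW}.
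Hence $2\pi(\cosh r-1)\le4\pi(k-1)$.
\end{proof}

\begin{proof}[Proof of \cref{cheeger}]
Apply \cref{main} to the subgroup, and project the sweep-out to $M_0$.
The volume of the projection varies continuously, and by (P5) its perimeter is at most $4\pi(k-1)$.
We thus get $E\subset M_0$ with $\vol(E)=\vol(M_0)/2$ and $\Per(E)\le4\pi(k-1)$.
This proves the first inequality.

The second is a form of Buser's inequality, which we verify directly.
Let $S$ be the operator on $L^2(M_0)$ given by averaging over spheres of radius $3$ in $\HH^3$.
It is the function $\varphi(\lambda)=\sinh(3s)/(s\sinh3)$ of the Laplacian, where $\lambda=1-s^2$.
We have $\varphi(0)=1$, and $\varphi(\lambda)\le3/\sinh3<0.3$ for $\lambda\ge1$.
The power series in $s^2$ shows that $\varphi$ is convex on $[0,1]$.
Hence $1-\varphi(\lambda)\ge0.7\min\{\lambda,1\}$.

Set $u=\chi_E-1/2$.
For a unit tangent vector $v$, let $c_v$ be the geodesic it determines, and normalise the Liouville measure to have total mass $\vol(M_0)$.
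This measure is invariant under the geodesic flow, and the mean of $|\cos\theta|$ on the unit sphere is $1/2$.
Therefore
$$2\langle u,u-Su\rangle=\int|u(c_v(3))-u(c_v(0))|\,dv\le\tfrac32\Per(E).$$
Here the equality holds because the integrand is $0$ or $1$; the inequality holds for smooth functions, with $|Du|$ on the right, and passes to $u$ by approximation.
Since $u$ has mean zero and $\|u\|^2=\vol(M_0)/4$, we get
$$0.35\min\{\lambda_1(M_0),1\}\vol(M_0)\le6\pi(k-1).$$
Finally, $6\pi/0.35<54$.
\end{proof}

\begin{proof}[Proof of \cref{arithmetic}]
Congruence arithmetic Kleinian groups have $\lambda_1\ge3/4$, and maximal arithmetic groups are congruence; see \cite{ABSW} for both facts.
The first statement now follows from \cref{cheeger}.
By the same corollary, a maximal arithmetic group containing a $k$-generator lattice has covolume at most $72(k-1)$.
By Borel \cite{Bor}, there are only finitely many conjugacy classes of arithmetic groups of bounded covolume.
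\end{proof}

\begin{proof}[Proof of \cref{cost}]
(1) Let $S$ be the generating set.
Fix a ball $B\subset\HH^3$ whose $G$-translates are pairwise disjoint, and a ball $B'$ containing $B$ and every $sB$ with $s\in S$.
The constants $c_1,c_2,c_3$ below do not depend on $i$.
Set $k=\rank(G_i)$, and let $\tilde E_t\subset\HH^3$ be the preimage of the sweep-out of $\HH^3/G_i$ given by \cref{main}.
Choose $t$ so that the function
$$a(g)=\vol(\tilde E_t\cap gB)/\vol(B)$$
on $G_i\backslash G$ has mean $1/2$.

By the $L^1$ Poincar\'e inequality on $B'$, both $\min\{a(g),1-a(g)\}$ and $|a(g)-a(gs)|$ are at most $c_1$ times the perimeter of $\tilde E_t$ in $gB'$.
The translates of $B'$ overlap with bounded multiplicity.
Summing over cosets and generators, we obtain
$$\sum_g\min\{a(g),1-a(g)\}+\sum_{g,s}|a(g)-a(gs)|\le c_2(k-1).$$
The expander property gives $\sum_g|a(g)-\frac12|\le c_3\sum_{g,s}|a(g)-a(gs)|$.
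As $|a-\frac12|+\min\{a,1-a\}=\frac12$, we conclude that $[G:G_i]\le2c_2(1+c_3)(k-1)$.

(2) We follow Ab\'ert-Nikolov \cite{AN}.
They proved that, for a decreasing sequence of finite-index normal subgroups $G_i$ with trivial intersection, the action of $G$ on $\varprojlim G/G_i$ has cost
$$1+\lim_{i\to\infty}\frac{\rank(G_i)-1}{[G:G_i]}.$$

By rigidity, $G$ can be defined over a number field.
The adjoint representation and restriction of scalars then embed it in some $\mathrm{GL}_d(\mathbb Z[1/q_0])$.
Its complex Zariski closure lies in a product of copies of $\PSL_2(\CC)$ and projects onto each factor, so it is semisimple.
By Salehi Golsefidy-Varj\'u \cite{SV}, the Cayley graphs of the reductions of such a group modulo square-free integers prime to $q_0$ are expanders.
Let $G_i$ be the kernel of the reduction modulo the product of the first $i$ primes not dividing $q_0$.
By (1), the resulting action has cost greater than $1$.

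On the other hand, by Agol \cite{AgV} and Wise \cite{Wi}, $G$ has a subgroup of finite index of the form $F\rtimes\langle\tau\rangle$, where $F$ is finitely generated and $\tau$ has infinite order.
Take decreasing characteristic subgroups $F_i$ of finite index in $F$ with trivial intersection.
Take integers $m_i\to\infty$, each dividing the next, such that $\tau^{m_i}$ acts trivially on $F/F_i$.
The normal subgroup $\langle F_i,\tau^{m_i}\rangle$ of $F\rtimes\langle\tau\rangle$ has index $m_i[F:F_i]$ and rank at most $[F:F_i]\rank(F)+1$.
So $F\rtimes\langle\tau\rangle$ has a free action of cost $1$, and the induced action of $G$ also has cost $1$ by \cite{Ga}.
\end{proof}

\end{document}
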